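\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Ga}{\mathbb G_a}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The finite orbit condition and multiplicity bounds independent of the local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $G$ act on a symplectic space $V$, and suppose that the moment map is generically finite-to-one on orbits. We show that the multiplicities of $G$ in a Weil representation are bounded by a constant that depends neither on the representation nor on the non-archimedean local field, provided the residue characteristic is large. Function fields are included. The result holds for every subgroup of $G\ltimes H_V$ that satisfies the finite orbit condition, where $H_V$ is the Heisenberg group. For $V=0$ it proves the conjecture of Aizenbud and Avni on spherical varieties for these fields.
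\end{abstract}

\maketitle

\section{Introduction}

\subsection{The finite orbit condition}
Let $K$ be a compact connected group of unitary transformations of $V$. Benson, Jenkins, Lipsman and Ratcliff \cite{BJLR} showed that $K\subset K\ltimes H_V$ is a Gelfand pair exactly when each coadjoint orbit meets $\mathfrak k^\perp$ in finitely many $K$-orbits. Guillemin and Sternberg \cite{GS} had found a generic form of this criterion for compact groups. The proof in \cite{BJLR} first obtains \emph{bounded} multiplicities. Since the orbit condition is algebraic, one may ask whether it bounds multiplicities for noncompact groups and over other fields, by a number that depends only on the geometry.

Let $G$ be a connected reductive group over a field $F$, acting linearly on a symplectic space $(V,\beta)$. Give $H_V=V\times\Ga$ the product $(v,t)(v',t')=(v+v',t+t'+\frac12\beta(v,v'))$, and put
$$J=G\ltimes V,\qquad \tilde J=G\ltimes H_V .$$
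We lift $vg\in J$ to $(v,0)g\in\tilde J$. We identify $\fj^*=\fg^*\oplus V^*$ with the linear forms on $\Lie\tilde J$ that equal $1$ on the generator of $\Lie\Ga$. Then $J$ acts affinely on $\fj^*$, and its orbits are coadjoint orbits of $\tilde J$.

A \emph{datum} $(J,H,f)$ consists of such a group, a smooth connected subgroup $H\subset J$ with inverse image $\tilde H\subset\tilde J$, and a character $f$ of $\Lie\tilde H$ that equals $1$ on the central generator. Put $E=\{\eta\in\fj^*:\eta|_{\Lie\tilde H}=f\}$. The finite orbit condition is
\begin{equation}
\fj\eta\cap\fh^\perp=\fh\eta\quad\text{for generic }\eta\in E.\tag{FOC}
\end{equation}
In characteristic zero it says that, geometrically, each coadjoint orbit cuts out finitely many $H$-orbits on a dense open part of $E$. The datum has \emph{complexity at most $D$} if $\dim V\le D$ and $G$, $H$ can be defined in $GL_D\times(Sp(V)\ltimes V)$ by equations of degree at most $D$.

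Let $F$ be a non-archimedean local field or a finite field, with a nontrivial additive character $\psi$. A \emph{Weil representation} is a smooth representation $\omega$ of $\tilde J(F)$ that restricts to the irreducible representation of $H_V(F)$ with central character $\psi$. One exists if $F$ is finite, and otherwise exactly when the metaplectic $\mathbb C^\times$-extension splits over $G(F)$. This happens, for example, when $G$ acts through a unitary group. A smooth character $\chi$ of $\tilde H(F)$ \emph{belongs to $f$} if $\chi(\exp Z)=\psi(f(Z))$ for all nilpotent $Z$.

\begin{thm}\label{main}
For every $D$ there is a constant $C$ with the following property. Let $F$ be a non-archimedean local field, of any characteristic, whose residue characteristic exceeds $C$. Let $(J,H,f)$ be a datum over $F$ of complexity at most $D$ that satisfies {\rm(FOC)}. Then
$$\dim\Hom_{\tilde H(F)}(\pi\otimes\omega,\chi)\le C$$
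for every irreducible smooth representation $\pi$ of $G(F)$, every Weil representation $\omega$, and every $\chi$ belonging to $f$.
\end{thm}

The orbit condition is also necessary, in the sense of Lemma~\ref{converse}.

\subsection{The moment map}
Each $\eta\in\fj^*$ is moved into $\fg^*$ by a unique element $v(\eta)\in V$, which depends linearly on $\eta|_V$. The difference $v(\eta)\eta-\eta|_\fg$ is $\pm\frac12\tau(v(\eta))$, where $\tau(v)(A)=\beta(v,Av)$ is the moment map. Hence for $H=G$ and $f|_\fg=0$, (FOC) says that $\tau$ is finite-to-one on the $G$-orbits of a dense open set. We obtain the following counterpart of \cite[Theorem 2]{BJLR}.

\begin{thm}\label{weil}
Let $G$ and $V$ be defined over a number field $F_0$, and assume that a Weil representation exists over every non-archimedean local field $F\supset F_0$. The map $\tau$ is generically finite-to-one on $G$-orbits if and only if there is a constant $C$ such that
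$$\dim\Hom_{G(F)}(\omega,\pi)\le C$$
for all such $F$ of residue characteristic greater than $C$ and all irreducible smooth $\pi$.
\end{thm}

\subsection{Spherical varieties}
The case $V=0$ gives our other application.

\begin{thm}\label{sph}
Let $G$ be a reductive group scheme over $\mathbb Z$, acting on a scheme $X$ of finite type such that $X(\mathbb C)$ is spherical. There is a constant $C$ such that
$$\dim\Hom_{G(F)}\bigl(\pi,C^\infty(X(F))\bigr)\le C$$
for every non-archimedean local field $F$ of residue characteristic greater than $C$ and every irreducible smooth $\pi$.
\end{thm}

For these fields this is Conjecture C of Aizenbud and Avni \cite{AA2}, in its strongest form, where both $F$ and $\pi$ vary. Some restriction on the residue characteristic is needed. If $\mathbb G_m$ acts on itself through squares, the trivial character has multiplicity $|F^\times/F^{\times2}|$, which is unbounded on $2$-adic fields. We do not treat small residue characteristic, rings of integers, or genuine representations of nonsplit metaplectic covers.

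\subsection{Related work}
Over $\mathbb R$, bounded multiplicity is characterized geometrically by Kobayashi and Oshima \cite{KO} and by Kitagawa \cite{Ki}. Over a $p$-adic field, finiteness was proved for symmetric spaces by Delorme \cite{De} and for wavefront varieties of split groups by Sakellaridis and Venkatesh \cite{SV}. The closest result to Theorem~\ref{sph} is Dagan's uniform bound for symmetric pairs in large residue characteristic \cite{Da}. Maktouf and Torasso \cite{MT} relate the moment map to restrictions of $\omega$ to anisotropic tori.

The analogue of Theorem~\ref{sph} for finite fields is due to Aizenbud--Avni \cite{AA1} and Shechter \cite{Sh}; Lemma~\ref{finite} extends their method to Weil representations. Like Hakim and Murnaghan \cite{HM} in the symmetric case, we apply Mackey theory to Yu's supercuspidal representations. The main difficulty is to bound the number of double cosets that contribute. We show that all but boundedly many are unstable, and that an unstable one contributes nothing. The first argument draws on Knop's torus orbits in cotangent bundles \cite{Kn}, the second on Howe's contraction argument \cite{Ho}. Lemma~\ref{geom} is a symplectic form of the finiteness theorem of Brion and Vinberg \cite{Br,Vi}; compare the conjectures in \cite{FGT}.

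\section{Geometry of the orbit condition}

In this section the ground field is algebraically closed of characteristic zero. Put $X=J/H$. For $x=gH$ let $E_x=gE$, and let $f_x$ be the conjugate of $f$. The variety $Y=\{(x,\eta):\eta\in E_x\}$ is a twisted cotangent bundle. Its symplectic form $\Omega$ pulls back to $d\langle\eta,g^{-1}dg\rangle$ on $J\times E$, with $g$ lifted to $\tilde J$, and $\mu(x,\eta)=\eta$ is a moment map.

The kernel of $d\mu$ is the symplectic orthogonal of the tangent space to the orbit. So (FOC) holds if and only if the generic fibres of $\mu$ are isotropic. In that case, if the generic orbits in $\mu(Y)$ have dimension $2d$ and codimension $r$, the generic fibres have dimension $r$ and
\begin{equation}\label{dim}
\dim X=d+r .
\end{equation}

Choose a Borel subgroup $B=TU$ of $G$ and a $B$-stable Lagrangian $\ell\subset V$. The groups $Q=B\ltimes\ell$ and $N=U\ltimes\ell$ lift to subgroups of $\tilde J$. Every coadjoint orbit meets $\fn^\perp$ in a nonempty isotropic set, and $\eta\mapsto\eta|_\ft$ on $\fn^\perp$ gives a finite-to-finite correspondence between orbits and points of $\ft^*$. Translation by $v(\eta)$ reduces these facts to the case $V=0$, for which see \cite[\S3.3]{CG}. Call $x$ \emph{relevant} if $E_x$ meets $\fn^\perp$, and let $\fa_x\subset\ft^*$ be the image of $E_x\cap\fn^\perp$.

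Fix a relevant point $x_0$, and consider a variable point $kb(x_0,\eta_0)$ with $k\in J$, $b\in Q$ and $\eta_0\in\fn^\perp$. Let $t\in T$ be the image of $b$, and put $\zeta=b\eta_0$, $\theta=\zeta|_\ft$. Expanding the Maurer--Cartan form of $kb$ gives
\begin{equation}\label{darboux}
\Omega=d\langle\zeta,k^{-1}dk\rangle+\langle d\theta\wedge\dlog t\rangle .
\end{equation}
On a family where $\mu=k\zeta$ is constant, the first term vanishes. Indeed, up to sign it is then the Kirillov form pulled back by $\zeta$, which takes values in $\fn^\perp$.

\begin{lem}\label{geom}
The following are equivalent:
{\rm(a)} condition {\rm(FOC)};
{\rm(b)} every subvariety of a fibre of $\mu$ is isotropic;
{\rm(c)} there are finitely many relevant $Q$-orbits in $X$.
\end{lem}

\begin{proof}
The affine space $\fa_x$ is determined by a subtorus of $T$ and a homomorphism from it to the largest torus quotient of $H$. These do not vary in families. Hence the relevant set is a finite union of smooth irreducible $Q$-stable pieces $\Sigma$, on each of which $\fa_x$ and the dimensions of the $Q$- and $N$-orbits are constant. For $\theta\in\fa_x$,
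$$\Lambda_{\Sigma,\theta}=\{(x,\eta)\in Y:x\in\Sigma,\ \eta\in\fn^\perp,\ \eta|_\ft=\theta\}$$
is an affine bundle over $\Sigma$.

Suppose that $\Lambda_{\Sigma,\theta}$ meets a $J$-stable open set in which the fibres of $\mu$ are isotropic. In that set, and over a single orbit, $\Omega$ is the pullback of the Kirillov form up to sign. So $\Lambda_{\Sigma,\theta}$ is isotropic. If $u$ is a $Q$-invariant rational function on $\Sigma$, extended locally to $X$, then translation by $du$ preserves $\Lambda_{\Sigma,\theta}$. The contraction of this vector field with $\Omega$ is $\pm du$, so $u$ is constant. Thus $\Sigma$ is one orbit.

This proves that (b) implies (c). It also shows that under either (a) or (c), the generic point of $Y$ has the form $g(x_0,\eta_0)$, with $x_0$ fixed and $\eta_0\in\fn^\perp$, over a finite extension of the function field.

Assume that it has this form, and let $Z$ be an irreducible subvariety of a fibre. On a normal model of the extension, choose a divisor $\{s=0\}$ dominating $Z$. Since $G/B$ is complete and $v(\mu)$ is regular, $g=kb$ with $b\in Q$ and $k$ regular along the divisor. The first term of \eqref{darboux} is regular and restricts to zero on the divisor. Write $\theta=\theta_0+s\theta_1$ and $t=\lambda(s)t_1$, with $\theta_0$ constant and $\theta_1,t_1^{\pm1}$ regular. Then the second term is regular, and is a sum of multiples of $s$ and of $ds$. It too restricts to zero. This gives (b), which implies (a).
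\end{proof}

\section{Multiplicities over finite fields}

From now on we use ultraproducts over a fixed nonprincipal ultrafilter on $\mathbb N$. An algebraic object over an ultraproduct of fields comes from objects of bounded complexity over almost all the factors. Representations and characters are understood to be sequences of such, and a dimension is \emph{finite} if it is bounded for almost all indices. We use two consequences of saturation. A decreasing sequence of nonempty ultraproducts of sets has a common point. An ultraproduct of sets is either finite or uncountable.

In this section $k$ is an ultraproduct of finite fields $k_i$ whose characteristics tend to infinity, $(J,H,f)$ is a datum over $k$, and $\chi$ belongs to $f$. Let $\tilde f:\tilde H\to\Ga$ be the homomorphism whose differential agrees with $f$ on nilpotent elements. Choose an isogeny
$$\hat H=(S\times H_{\rm sc})\ltimes\tilde H_u\longrightarrow\tilde H,$$
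with $S$ a torus, $H_{\rm sc}$ semisimple and simply connected, and $\tilde H_u$ the unipotent radical. On $\hat H(k)$, the character $\chi$ is $\psi\circ\tilde f$ times a character of $S(k)$.

\begin{lem}\label{finite}
If {\rm(FOC)} holds, then $\Hom_{\tilde H(k)}(\sigma\otimes\omega,\chi)$ has finite dimension for every irreducible representation $\sigma$ of $G(k)$.
\end{lem}

\begin{proof}
Work over $k_i=\mathbb F_q$, with constants independent of $i$. Twisting $\sigma$, take $\omega$ to be the standard Weil representation. The character of $\sigma$ is a constituent of a genuine character $\sum c_jR_{T_j}(\theta_j)$, where the $R_{T_j}(\theta_j)$ are Deligne--Lusztig characters and $\sum|c_j|$ is bounded in terms of the root system \cite[Chapters 3, 4]{Lu1}; see also \cite{Sh}. It therefore suffices to prove
\begin{equation}\label{sum}
\sum_{h\in\hat H(\mathbb F_q)}R_T(\theta)(h)\,\operatorname{tr}\omega(h)\,\chi(h)^{-1}=O(q^{\dim\hat H}).
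\end{equation}

Put $\dot G=\{(g,B')\in G\times G/B:g\in B'\}$. The function $R_T(\theta)$ is the trace function of a pure complex of weight zero that is geometrically the direct image of a Kummer sheaf on $\dot G$ \cite{Lu2}.

The function $\operatorname{tr}\omega$ is the trace function, over all finite extensions, of a pure complex $\mathcal W$ of weight zero on $Sp(V)\times V$ \cite{GH}. This complex is multiplicative under twisted convolution, up to shift and twist. Where $g-1$ is invertible it is a rank one local system with quadratic phase in $V$. Convolution with its fibre at such a $g$ is a Fourier transform, up to rank one twists and a change of variables. Translating into this open set, we see that the pullback of $\mathcal W$ to $\dot G\times V$ is a shifted irreducible perverse sheaf.

Over a field of definition of $\ell$, the Schr\"odinger model writes the same trace function on $\dot G\times V$ as a sum over the fixed points of $vg$ in $V/\ell'$, where $\ell'$ is the Lagrangian attached to $B'$. The corresponding direct image is locally a partial Fourier transform of a rank one local system on a graph. It is thus also a shifted irreducible perverse sheaf, and by Chebotarev's theorem the two complexes are isomorphic.

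By the projection formula, the sum in \eqref{sum} is the trace of Frobenius on a complex of weights at most zero that is geometrically $R\Gamma_c(Z,\mathcal L)$, where
$$Z=\{(h,gQ)\in\hat H\times J/Q:hgQ=gQ\}.$$
The sheaf $\mathcal L$ is locally a product of Kummer and Artin--Schreier sheaves attached to functions of bounded degree. Its total Betti number is bounded independently of the characters \cite[Theorem 12]{Ka}.

The fibres of $Z\to J/Q$ are groups, on which $\mathcal L$ is multiplicative. Over a double coset that is not relevant, $\mathcal L$ is nontrivial on a subgroup $\Ga$, so these fibres have no cohomology. By Lemma~\ref{geom} there are finitely many other double cosets, and each contributes a piece of $Z$ of dimension $\dim\hat H$. So $H^j_c(Z,\mathcal L)=0$ for $j>2\dim\hat H$, and Deligne's bound gives \eqref{sum}.
\end{proof}

Let $G^1$ be a connected normal subgroup of $G$ that contains $G_{\rm der}$. Call the datum \emph{unstable relative to $G^1$} if some algebraic representation of $J$ contains an $H$-fixed vector $u\ne0$ with the following property. For every geometric point $\eta$ of $E$ there is a cocharacter $\lambda$ of $G^1$ such that
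\begin{equation}\label{unst}
\lim_{t\to0}\lambda(t)\,v(\eta)\eta\ \text{ exists},\qquad \lim_{t\to0}\lambda(t)\,v(\eta)u=0 .
\end{equation}
Only the signs of finitely many weights matter, and flag varieties are complete. So \eqref{unst} is a closed condition on $\eta$. If it holds for $(\eta,u)$, it holds for $(g\eta,gu)$ for all $g\in J$.

\begin{lem}\label{vanish}
Suppose that the datum is unstable relative to $G^1$, and that the centre of $G^1$ is anisotropic. Then $\Hom_{\tilde H(k)}(\sigma\otimes\omega,\chi)=0$ for every cuspidal $\sigma$.
\end{lem}

\begin{proof}
The ultraproduct of the Witt rings of the $k_i$ is henselian with residue field $k$ of characteristic zero, so it contains a copy of $k$. Thus all our data, and their instability, lift to the Witt ring $R$ of $k_i$ for almost all $i$. Fix such an $i$, let $L=R[1/p]$, and extend $\psi$ from $R/pR$ to $L$.

Let $H^\flat\subset\tilde H(L)$ be the image of $(S(R)\times H_{\rm sc}(L))\ltimes\tilde H_u(L)$. The description of $\chi$ above defines a character of $H^\flat$. A nonzero element of the Hom space gives a nonzero map from the inflation of $\sigma\otimes\omega$ to the compact induction of this character to $\tilde J(L)$, with image supported on $\tilde J(R)H^\flat$. Let $\mathcal M$ be the module that this image generates under $G^1(L)\ltimes H_V(L)$.

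The module $\mathcal M$ is a quotient of a tensor product. One factor is the Weil representation over $L$. The other is the representation of the metaplectic cover of $G^1(L)$ compactly induced from $\sigma|_{G^1(R)}$, which is admissible because $\sigma$ is cuspidal and the centre is compact. Hence $\mathcal M$ is admissible.

For $a,b\ge1$ put $\Lambda(a,b)=p^a\fg(R)\oplus p^bV(R)\oplus pR$ and $C(a,b)=\exp\Lambda(a,b)$. If $\phi\in\mathcal M$ transforms under $C(a,b)$ by $\psi\circ\eta\circ\log$ and $\phi(g)\ne0$, then this character agrees with the inducing character on the stabilizer of $gH^\flat$. By duality,
\begin{equation}\label{supp}
gE\ \text{ meets }\ \eta+p^{1-a}\fg^*(R)+p^{1-b}V^*(R).
\end{equation}

For $\eta\in E(L)$ the cocharacter in \eqref{unst} can be taken over $L$ \cite[Theorem 4.2]{Ke}. By the Iwasawa decomposition it can be taken $G^1(R)$-conjugate to one of finitely many cocharacters over $R$. Choose $n\ge1$ such that the elements $\lambda(p)^{\pm1}$ send $\fj(R)$ into $p^{-n}\fj(R)$, and put $a=2n+1$.

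Write the representation containing $u$ as a sum of $G$-submodules $\mathcal V_j$ such that $\Lie V$ raises the index. Use the norm $\max_j\epsilon^j\|\cdot\|_j$, where $\|\cdot\|_j$ is the lattice norm on $\mathcal V_j$. For small $\epsilon$ this norm is invariant under $p^{-n}V(R)$.

Let $\phi\in\mathcal M$ be fixed by $C(a,1)$, with $\phi(g)\ne0$. We construct another such pair $(\phi',g')$ with $\|g'u\|\le|p|\,\|gu\|$.

Under $C(a-n,1)$ the function $\phi$ is a sum of eigenfunctions, with characters given by elements $\eta_1\in p^{1-a}\fg^*(R)$. Choose a component $\phi_1$ with $\phi_1(g)\ne0$, and a point $\eta\in gE$ furnished by \eqref{supp}. Then
$$v=v(\eta)\in V(R),\qquad v\eta\in\eta_1+p^{1-a+n}\fg^*(R).$$
Let $m=\lambda(p)$, where $\lambda$ satisfies \eqref{unst} for $(\eta,gu)$. Then $\|mvgu\|\le|p|\,\|gu\|$. Also $mv\eta$, and hence $m\eta_1$, lies in $p^{1-a}\fg^*(R)$. So $m\phi_1$ is fixed by $C(a,n+1)$.

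Under $C(a,1)$ the function $m\phi_1$ is therefore a sum of eigenfunctions, with characters given by elements $\eta_2\in p^{-n}V^*(R)$. Choose a component $\phi_2$ with $\phi_2(mg)\neq0$. The element $v_2=v(\eta_2)\in p^{-n}V(R)$ normalizes $C(a,1)$, and $v_2\eta_2\in p^{1-a}\fg^*(R)$. Thus $\phi'=v_2\phi_2$ is fixed by $C(a,1)$ and is nonzero at $g'=v_2mg$. As $g'$ and $mvg$ differ by an element of $p^{-n}V(R)$, we have $\|g'u\|\le|p|\,\|gu\|$.

The space $\mathcal M^{C(a,1)}$ is nonzero and finite-dimensional. Its members are supported in one set that is compact modulo $H^\flat$, and $\|gu\|$ is bounded away from zero on that set. Repeating the construction gives a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Suppose that the theorem fails for some $D$. There are then counterexamples over fields $F_i$ whose residue characteristics and multiplicities tend to infinity. Let $\F$ be the ultraproduct, with valuation ring $O$, maximal ideal $\fp$ and residue field $k$. Rescaling $\beta$ and $f$, we assume that $\psi$ is trivial on $\fp$ but not on $O$. We have a datum over $\F$ satisfying (FOC), and we shall show that its multiplicity is finite.

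The field $\F$ is henselian of residue characteristic zero, and has finitely many extensions of each degree. So the $\F$-points of a homogeneous space form finitely many orbits \cite{BS}. Let $\K$ be an algebraic closure of $\F$, with valuation ring $\cO$ and value group $\Gamma$. A bar denotes reduction.

\subsection{Two reductions}
\emph{We may assume that $\pi$ is supercuspidal and that the maximal split central torus $A$ of $G$ acts trivially on $V$.}

Write $\pi$ as a quotient of the representation induced from a supercuspidal $\pi_1$ of a Levi factor $L$ of a parabolic subgroup $P=LU_P$. Let $\lambda$ be a generic cocharacter of the split centre of $L$ that defines $P$. Let $V^\lambda$ and $V^+$ be the parts of $V$ of zero and positive weight, and put
$$\mathsf P=P\ltimes(V^\lambda\oplus V^+),\qquad\mathsf U=U_P\ltimes V^+.$$
By the mixed Schr\"odinger model, $\pi\otimes\omega$ is a quotient of the compact induction from $\tilde{\mathsf P}(\F)$ of $\pi_1\otimes\omega_1$, where $\omega_1$ is a Weil representation for $\mathsf P/\mathsf U=L\ltimes V^\lambda$.

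The $\mathsf P(\F)$-orbit of $x$ supports no equivariant functional unless $f_x$ vanishes on $\Lie(\mathsf U\cap J_x)$. If it does vanish, the image of $(\mathsf P\cap J_x)^\circ$ defines a datum for $L\ltimes V^\lambda$. The relevant orbits of that datum map finite-to-one to relevant $Q$-orbits in $\mathsf Px$, for $\mathsf U\subset Q\subset\mathsf P$, and there is at least one of them. By Lemma~\ref{geom}, only finitely many $\mathsf P(\F)$-orbits occur, and their data satisfy (FOC). The other strata carry no equivariant distributions \cite[Theorem 6.9]{BZ}. So the multiplicity is at most a finite sum of multiplicities of $\pi_1\otimes\omega_1$ for these data. This is the first reduction.

Call an element \emph{topologically unipotent} if it lies in a pro-$p$ subgroup. For a reductive group and large $p$, a smooth character factors on such elements through the largest torus quotient. Indeed, the abelianization of the rational points of the derived group has order prime to $p$, and isogenies of degree prime to $p$ are bijective on such elements.

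\emph{We may also assume that $X$ is quasi-affine, that $f=d\tilde f$ for a homomorphism $\tilde f:\tilde H\to\Ga$, and that $\chi=\psi\circ\tilde f$ on topologically unipotent elements.}

Define $\tilde f$ as in Section 3, and let $S$ be the largest torus quotient of $H$. On topologically unipotent elements, $\chi/(\psi\circ\tilde f)$ is given by a character $\chi_S$ of $S(\F)$. Replace $G$, $H$, $f$, $\pi$, $\chi$ by $G\times S$, the graph of $H\to S$, $d\tilde f$, $\pi\otimes\chi_S^{-1}$, $\chi\chi_S^{-1}$. The multiplicity and the relevant orbits are unchanged. Every algebraic character of $H$ now extends to $J$, so $X$ is quasi-affine by Chevalley's theorem.

\subsection{Characters of tori}
The fields $F_i$ need not have an exponential map. The next lemma is a substitute for one.

For a torus $S$ over $\F$, let $S(\F)_s$ be the Moy--Prasad filtration. Let $\log_n$ be the logarithm series truncated at order $n$, computed in a faithful representation and projected to $\mathfrak s$. A \emph{Nash function} is an element of the ultraproduct of the Tate algebras $F_i\langle t\rangle$ that is algebraic over $\F(t)$. It defines a function on $O$ and has a Gauss valuation. If it is integral, its reduction is an ordinary polynomial in $k[t]$. A \emph{Nash curve} is a point with Nash coordinates.

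\begin{lem}\label{tori}
For each smooth character $\varphi$ of $S(\F)_{0+}$ there is $\gamma\in\mathfrak s^*(\F)$ with the following properties.

{\rm(a)} Suppose that $\varphi$ has depth $r$ on a subtorus $S'$, and that $ms>r$ for some $m\in\mathbb N$. Then $\varphi=\psi\circ\gamma\circ\log_n$ on $S'(\F)_s$ for large $n\in\mathbb N$.

{\rm(b)} Let $z$ be a Nash curve in $S$ with $\bar z=1$ and $z(0)=1$, and let $g$ be a Nash function with $g(0)=0$. Put
$$\Phi=\varphi(z)\psi(g),\qquad\alpha=\gamma(\dlog z)+dg.$$
If $\alpha$ is integral, then $\Phi=\psi\circ P$ for some $P\in O[t]$ with $d\bar P=\bar\alpha$. Otherwise $\Phi$ is nonconstant on some coset of $\fp$.
\end{lem}

\begin{proof}
Let $r$ be the depth on $S$. If $r=0$ take $\gamma=0$. If $r>0$, let $\Delta$ be the convex subgroup of all $s\in\Gamma$ with $m|s|<r$ for every $m\in\mathbb N$.

(a) Suppose $r>0$. The depth on a product of subtori is the maximum of their depths. So there is a largest subtorus $S_1\ne S$ whose depth is in $\Delta$. Choose a complement $S_2$ up to isogeny, and define $\gamma$ on $\mathfrak s_1$ by induction. For $s=r/m$ and large $n$, the map $\log_n$ identifies $S_2(\F)_s/S_2(\F)_{r+}$ with its additive analogue. Hence $\varphi$ is given there by a linear form. By saturation one form works for all $m$, and we take it for $\gamma|_{\mathfrak s_2}$. A subtorus not contained in $S_1$ has depth outside $\Delta$. In the range required for it, the $S_1$-components of both sides of (a) are trivial. This proves (a).

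(b) We deduce (b) from (a) by induction on $\dim S$. If $S=1$, write $g=cg_0$ with $\bar g_0$ a nonconstant polynomial. If $c\in O$ the claim is clear. Otherwise choose $a$ with $\bar g_0'(\bar a)\ne0$. By Hensel's lemma $g(a+\fp)=g(a)+c\fp$, and $\psi$ is nonconstant on this set.

Call $z$ \emph{deep} if some multiple $m\val(z-1)$ exceeds $r$. In that case (a) lets us absorb $\gamma(\log_nz)$ into $g$, which reduces us to $S=1$.

Suppose that $z$ is not deep. Reduce it using the coarser Gauss valuation with values in $\Gamma/\Delta$. This gives an algebraic curve $z^\sharp$ in $S$, generating a subtorus $S'$. If $S'\neq S$, write $z=z'z''$ with $z'$ in $S'$ and $z''$ in a complement. Then $z''$ is deep, so we absorb it and apply the induction hypothesis to $S'$.

If $S'=S$, the residues of $\dlog z^\sharp$ span $\mathfrak s$. The leading term of $\gamma(\dlog z)$ for the coarser valuation therefore has a nonzero residue, and the exact form $dg$ cannot cancel it. Since $\val\gamma=-r$, we get $\val\alpha\le-r$ modulo $\Delta$. Restrict to a disc of valuative radius about $r/2$, centred at a point where $\alpha$ attains its Gauss valuation. There $z$ is a constant times a deep curve, and $\alpha$ is still not integral. So $\Phi$ is nonconstant on this disc.
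\end{proof}

\subsection{The type of $\pi$}
By Fintzen's theorem \cite{Fi}, which holds in every characteristic when $G$ is tame and $p$ does not divide the order of the Weyl group, $\pi$ arises from Yu's construction \cite{Yu}. The construction provides:
\begin{itemize}
\item twisted Levi subgroups $M=G^0\subsetneq\dots\subsetneq G^e=G$, with $Z(M)/A$ anisotropic, and a vertex $o$ of the building of $M$;
\item characters $\varphi_j$ of $G^j(\F)$, which for $j<e$ are $G^{j+1}$-generic of depths $0<r_0<\dots<r_{e-1}$;
\item pro-$p$ groups $K^{j+1}=(G^j,G^{j+1})_{o,(r_j,r_j/2)}$, and an irreducible cuspidal representation $\rho_0$ of the reductive quotient of $M_{o,0}$.
\end{itemize}
The representation $\pi$ contains the representation $\rho_0\otimes\kappa_0\otimes\dots\otimes\kappa_{e-1}\otimes\varphi_e$ of $M_{o,0}K^1\cdots K^e$. Here $\kappa_j$ is a Heisenberg representation on $K^{j+1}$ and is trivial on the later factors. On the earlier factors it is $\varphi_j$ times a finite Weil representation.

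Over a finite extension of $\F$, the point $o$ is hyperspecial and lies in the apartment of a split maximal torus $T\subset M$. This gives Galois-stable reductive models of the $G^j$ over $\cO$. By the fixed point theorem in the building of $Sp(V)$, there is a self-dual lattice $V(\cO)$ stable under $G(\cO)$ and the Galois group. Put $V_o=V(\cO)\cap V(\F)$.

The vectors of $\omega$ fixed by the kernel of reduction on $V_o$ carry a finite Weil representation, twisted by a character $\nu$ of the stabilizer of $V_o$ in $G(\F)$. The stabilizer of $V_o$ in $Sp(V)$ is perfect, so its splitting lies in the metaplectic double cover. Hence $\nu^2$ extends to $G(\F)$.

It follows that $\varphi=\nu\varphi_0\cdots\varphi_e$ factors through $M/M_{\rm der}$ on the topologically unipotent elements of $M_{o,0}$. Lemma~\ref{tori} attaches to it an $M$-fixed element $\gamma\in\fm^*\subset\fj^*$. On the pro-$p$ part of the image of $(M\cap G^{j+1}_{\rm der})^\circ$ we have $\varphi=\varphi_0\cdots\varphi_j$. By genericity and Lemma~\ref{tori}(a), $\val\gamma(\alpha^\vee)=-r_j$ for each root $\alpha$ of $G^{j+1}$ that is not a root of $G^j$. For such a root choose $\epsilon_\alpha\in\K$ of valuation $r_j/2$, and put
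$$\fL=\fm(\cO)\oplus\mathfrak w\oplus V(\cO),\qquad \mathfrak w=\bigoplus_\alpha\epsilon_\alpha\fg_\alpha(\cO),\qquad\beta'=\beta+\gamma([\,\cdot\,,\cdot\,]).$$
This is a Galois-stable Lie lattice. Its reduction is $\fm\ltimes W$, where $W$ is the reduction of $\mathfrak w\oplus V(\cO)$ and is abelian. The cocycle $\beta'$ is integral and reduces to a symplectic form on $W$. In particular $\fL$ acts on the affine lattice $\gamma+\fL^*$.

Over a valuation ring of residue characteristic zero, flat group schemes of finite type are smooth. Take the closure of $J$ in $G_\cO\times\operatorname{Aff}(\gamma+\fL^*)$, and let $\cJ$ be its identity component. The reduction of $\fL$ acts faithfully, so $\Lie\cJ=\fL$. The special fibre is $J'=M\ltimes W$, with its affine action on $\fj'^*$ defined by $\bar\beta'$.

Inertia acts on $J'$ through a finite group $I$. The identity component of $J'^I$ is a $k$-group $J_0=M_0\ltimes W_0$. By tame descent, $M_0$ is the reductive quotient at $o$, and
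$$K=(M_{o,0}K^1\cdots K^e)\ltimes V_o$$
is the group of points of $J(\F)\cap\cJ(\cO)$ that reduce into $J_0$; see \cite[\S2]{Yu}. It maps onto $J_0(k)$. We have found a representation $\rho$ of $\tilde K$ inside $\pi\otimes\omega$, and we now describe it in coordinates.

Let $c_j$ be the local inverse of the map $G^j_{\rm der}\to\fg^j_{\rm der}$ obtained by projecting $\frac12(\operatorname{Ad}g-\operatorname{Ad}g^{-1})$ with the trace form. It is algebraic and equivariant, and agrees with $\exp$ to second order. Split $w\in\mathfrak w$ as $w_1+\dots+w_e$ according to the chain $G^j$, and put $c(w)=c_e(w_e)\cdots c_1(w_1)$.

The map $(v,w,m)\mapsto vc(w)m$ reduces to the isomorphism $W\times M\to J'$. By Hensel's lemma, each element of $K$ has a unique such factorization over $\F$, and Nash curves have Nash factors.

The element $c_{j+1}(w_{j+1})$ is topologically unipotent and lies in $G^{j+1}_{\rm der}$. So it acts trivially in every tensor factor of $\rho$ except $\kappa_j$. The Campbell--Hausdorff formula to second order shows that its action there depends only on $\bar w_{j+1}$ and has cocycle $\psi(\frac12\bar\beta')$. Therefore
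\begin{equation}\label{type}
\rho(g)=\varphi(m)\,(\sigma\otimes\omega_0)(\bar g)\qquad\text{for }g=vc(w)m\in K.
\end{equation}
Here $\omega_0$ is a Weil representation of $\tilde J_0(k)$, and $\sigma$ is a twist of $\rho_0$ by a character. In particular $\sigma$ is irreducible and cuspidal.

The representation $\pi\otimes\omega$ is irreducible, and $A(\F)$ acts on it by scalars. So it is a quotient of the compact induction of $\rho$ from $A(\F)\tilde K$. Mackey's formula gives
\begin{equation}\label{mackey}
\dim\Hom_{\tilde H(\F)}(\pi\otimes\omega,\chi)\le\sum_x m_x,\qquad m_x=\dim\Hom_{\tilde K\cap\tilde J_x}(\rho,\chi_x),
\end{equation}
where $x$ runs over $A(\F)K\backslash J(\F)/H(\F)$ and $\chi_x$ is the conjugate of $\chi$.

\subsection{The datum attached to a double coset}
For $x\in X(\F)$ let $\cH$ be the closure of $J_x$ in $\cJ$. It is smooth, with Lie algebra $\fL\cap\fj_x$. Let $H'$ be the identity component of its special fibre.

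Suppose that $E_x$ meets $\gamma+\fL^*$. Then $f_x-\gamma$ is integral on $\Lie\cH$, and its reduction defines a datum $(J',H',f')$. The affine space $E'$ of this datum is the reduction of $(E_x-\gamma)\cap\fL^*$. Taking $I$-fixed points and identity components gives a datum $(J_0,H_0,f_0)$ over $k$.

\begin{lem}\label{resid}
If $m_x\ne0$, then $E_x$ meets $\gamma+\fL^*$, and
$$m_x\le\dim\Hom_{\tilde H_0(k)}(\sigma\otimes\omega_0,\chi_0)$$
for some $\chi_0$ belonging to $f_0$.
\end{lem}

\begin{proof}
Define $\cH$ over a finite Galois extension, restrict scalars to $O$, and take Galois fixed points. The result is a smooth group over $O$ with Lie algebra $\fL\cap\fj_x(\F)$. Its special fibre maps onto the $I$-fixed part of the special fibre of $\cH$, with unipotent kernel. Thus the reduction of $K\cap J_x$ contains $H_0(k)$.

For $h=vc(w)m\in K\cap J_x$ put $\Phi(h)=\chi_x(h)\varphi(m)^{-1}$. By \eqref{type}, any functional counted by $m_x$ transforms under $(\sigma\otimes\omega_0)(\bar h)$ by $\Phi(h)$. So $\Phi(h)$ depends only on $\bar h$. It defines a character $\chi_0$ of $\tilde H_0(k)$ for which the inequality holds.

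Let $Z\in\fL\cap\fj_x(\F)$ have nilpotent reduction $\bar Z\in\fj'$. By smoothness, over the henselization of $O[t]$ along $\fp$, there is a Nash curve $h(t)$ in $K\cap J_x$ with
$$h(0)=1,\qquad h'(0)=Z,\qquad \bar h(t)=\exp t\bar Z.$$
Its values are topologically unipotent. So Lemma~\ref{tori}(b) applies to $\Phi(h(t))$, which is constant on cosets of $\fp$. We get $\Phi(h(t))=\psi(P(t))$ with $P\in O[t]$ and $P'(0)\equiv(f_x-\gamma)(Z)$ modulo $\fp$. Note that a polynomial over $k$ on whose values $\psi$ is constant must be constant, as one sees by repeated differencing.

If $\bar Z=0$, then $\Phi(h(t))=1$, so $(f_x-\gamma)(Z)\in\fp$. By tame descent, $\Lie\cH$ is spanned by elements $a^{-1}Z$ with $Z$ of this kind and $0<\val a\le1$. Hence $f_x-\gamma$ is integral on $\Lie\cH$, which means that $E_x$ meets $\gamma+\fL^*$.

For general nilpotent $\bar Z$, the exponential of $t\bar Z$ in $\tilde J_0$ differs from our lift of $\bar h(t)$ by a central polynomial divisible by $t^2$. So $\chi_0(\exp t\bar Z)$ is $\psi$ of a polynomial with linear term $f_0(\bar Z)t$. It is also an additive character of $t$, so it equals $\psi(f_0(\bar Z)t)$.
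\end{proof}

Let $M^1$ be the identity component of the common kernel in $M$ of the $\F$-rational characters of $G$, and let $M_0^1\subset M_0$ be the corresponding subgroup. Its centre is anisotropic, because $o$ is a vertex and $Z(M)/A$ is anisotropic.

Choose a countable subfield $\F_0\subset\F$ over which the datum, $A$, $M$ and $\gamma$ are defined. Take it large enough that $T$ and $\cJ$ are defined over its algebraic closure $\K_0\subset\K$. Let $\Gamma_0$ be the value group of $\K_0$. These choices do not depend on $x$.

\begin{lem}\label{dich}
Suppose that $E_x$ meets $\gamma+\fL^*$. Then $(J_0,H_0,f_0)$ satisfies {\rm(FOC)}. Moreover, either it is unstable relative to $M_0^1$, or $\cJ(\cO)A(\K)x$ contains a point of $X(\K_0)$.
\end{lem}

\begin{proof}
\emph{Step 1: a generic point.}
The $\cO$-scheme $\cJ\times(E_x\cap(\gamma+\fL^*))$ is smooth with irreducible special fibre. Let $\cO'$ be its strict henselization at the generic point of that fibre. This is a valuation ring with value group $\Gamma$. Its fraction field $\K'$ is algebraically closed, because the residue characteristic is zero and $\Gamma$ is divisible.

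Let $(g,\xi_0)$ be the tautological $\cO'$-point. Then $(x',\xi)=g(x,\xi_0)$ is generic in $Y$ over $\K$, and its reduction is generic in the variety $Y'$ of $(J',H',f')$. Let $\K_1$ be the algebraic closure of $\K_0(\xi)$ in $\K'$, and let $\cO_1=\cO'\cap\K_1$.

Choose $Q$ with $T\subset B$. The map $J'\times\fm^*\to\fj'^*$ is smooth and surjective, and the flag variety of $M$ is complete. Hence
$$\xi=\kappa(\gamma+\zeta),\qquad\kappa\in\cJ(\cO_1),\quad\zeta\in\fm^*(\cO_1)\cap\fn^\perp .$$
Put $\theta=\zeta|_\ft$. Let $L$ be the centralizer of $\bar\theta$ in $M$, lifted to a Levi subgroup containing $T$, and let $S$ be its connected centre. The coroots of $M$ outside $L$ take unit values on $\theta$. So after conjugating by $(U\cap M)(\cO_1)$ we may assume that $\zeta\in\mathfrak l^*$. Then $S$ fixes $\gamma+\zeta$.

By Lemma~\ref{geom}, $\kappa^{-1}x'=bx_0$ with $b\in Q(\K')$ and $x_0\in X(\K_0)$ relevant. Let $t\in T(\K')$ be the image of $b$.

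\emph{Step 2: the orbit condition.}
Formula \eqref{darboux} reads
$$d\langle\xi_0,g^{-1}dg\rangle=d\langle\gamma+\zeta,\kappa^{-1}d\kappa\rangle+\langle d\theta\wedge\dlog t\rangle .$$
Multiplying $t$ by an element of $T(\K)$, we may suppose in this formula that $t\in T(\cO')$. If $\Theta$ is the Maurer--Cartan form of $\cJ$, then for $\eta\in\fL^*$
$$d\langle\gamma+\eta,g^{-1}dg\rangle=d\langle\eta,\Theta\rangle-\tfrac12\beta'(\Theta\wedge\Theta).$$
So every term is integral, and the symplectic form of $Y'$ pulls back to
$$d\langle\bar\zeta,\bar\kappa^{-1}d\bar\kappa\rangle+\langle d\bar\theta\wedge\dlog\bar t\rangle .$$
Both summands vanish on the generic fibre of the moment map $\bar\kappa\bar\zeta$. Thus $(J',H',f')$ satisfies (FOC). By Lemma~\ref{geom} all fibres of its moment map are isotropic. This property passes to $Y'^I$, so $(J_0,H_0,f_0)$ satisfies (FOC).

\emph{Step 3: a torus orbit.}
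Let $d,r$ and $d',r'$ be the numbers in \eqref{dim} for $Y$ and $Y'$. Then $d+r=d'+r'$. Orbit dimension cannot increase under reduction, so $d'\le d$. Also $r'$ is the transcendence degree of $\bar\theta$, and $\gamma+\theta\in\fa_{x_0}$, so $r'\le\dim\fa_{x_0}\le r$. All these inequalities are therefore equalities. This has two consequences.

First, $\xi-\gamma$ and its reduction have the same transcendence degree $2d+r$. So $\K_1$ is algebraic over $\K_0(s)$, for a tuple $s$ whose residues are algebraically independent over the residue field of $\K$. In particular the value group of $\K_1$ is $\Gamma_0$.

Second, $\bar\theta$ is generic in a translate of $\ft_0^\perp$, where $T_0$ is the image of $Q_{x_0}$ in $T$. So the coroots of $L$ lie in $\ft_0$, and $T=ST_0$. The orbit $S\kappa^{-1}x'$ then has dimension at least $\dim T/T_0=r$. It is therefore open in a component of $\mu^{-1}(\gamma+\zeta)$, which is defined over $\K_1$. Hence
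\begin{equation}\label{flat}
x'=\kappa zx_1,\qquad z\in S(\K'),\quad x_1\in X(\K_1).
\end{equation}

\emph{Step 4: the case of no new values.}
Suppose that $\val\delta(z)\in\Gamma_0$ for every character $\delta$ of $S/S_{x_1}A$. Then $z\in S(\cO')S(\K_0)S_{x_1}A$, so $\cJ(\cO')A(\K')x$ contains a point algebraic over $\K_0(s)$.

Choose a $\K_0$-variety, quasi-finite over the affine space of the tuple $s$, that contains this point. The statement that its fibre over $s$ meets the $\cJ A$-orbit of $x$ is a first-order condition on $s$ over the valued field $\K$. By quantifier elimination for algebraically closed valued fields, it is a Boolean combination of inequalities between valuations of polynomials. As $\bar s$ is generic, it remains true for all tuples of rational numbers outside a hypersurface. So $\cJ(\cO)A(\K)x$ meets $X(\K_0)$.

\emph{Step 5: the case of a new value.}
Suppose that $\val\delta(z)\notin\Gamma_0$ for some such $\delta$. Let $\F_1$ be the field $\F_0(X)^A$, evaluated at $x'$. By \eqref{flat}, $\delta(z)$ is algebraic over $\F_1(\xi)$. Choose coordinates on $\fL^*$ that restrict to affine coordinates on $\bar gE'$. Their values at $\xi-\gamma$ generate $\K_0\F_1(\xi)$ over $\K_0\F_1$, and their residues are algebraically independent over the residue field of $\K(g)$. These two fields thus have the same value group, so $\F_1$ has a value outside $\Gamma_0$.

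Since $X$ is quasi-affine, there are $A$-eigenfunctions $p_1,p_2\in\F_0[X]$ of the same weight with $\val(p_1(x')/p_2(x'))\notin\Gamma_0$. Choose a homomorphism $\epsilon:\Gamma\to\mathbb Q$ that kills $\Gamma_0$ but not this value. Define a rational cocharacter $\lambda$ of $S$ by $\langle\delta,\lambda\rangle=\epsilon(\val\delta(z))$ for all characters $\delta$ of $S$.

Let $\mathcal U_j$ be the $\cO$-module generated by $p_j$ under $\fL$. The elements of $\fL$ have integral eigenvalues in every algebraic representation. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal U_j$ is therefore finitely generated, with a basis in $\K_0[X]$. It is Galois-stable. It is also a $\cJ$-module, as one checks on $T$, $V$ and the root subgroups, the residue characteristic being zero.

Evaluation at $x$ maps $\mathcal U_j$ onto some $a_j\cO$. Its reduction is a nonzero vector $u_j$ in the reduction of $\Hom(\mathcal U_j,a_j\cO)$, fixed by $H'$ and by the Galois group. Since $p_j$ generates $\mathcal U_j$ and $\bar g$ is generic, $\val p_j(x')=\val a_j$.

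Decompose evaluation at $zx_1$ into $S$-weights. Because $x_1$ is defined over $\K_1$, a nonzero component of weight $\delta$ has valuation congruent to $\val\delta(z)$ modulo $\Gamma_0$. The components that survive reduction have valuation $\val a_j$. Hence $\bar\kappa^{-1}\bar gu_j$ is an eigenvector for $\lambda$, of weight $\epsilon(\val a_j)$.

Write $\lambda=\lambda^1+\lambda^A$, with $\lambda^1$ in $M^1$ and $\lambda^A$ in $A$. The two weights just found are different, while the two weights of $\lambda^A$ agree. So for one of the vectors, say $u$, the weight of $\lambda^1$ is nonzero. A suitable multiple of $\lambda^1$ fixes $\bar\zeta$ and contracts $\bar\kappa^{-1}\bar gu$ to zero. This is \eqref{unst} at the generic point of $E'$, and hence it holds on all of $E'$.

At an $I$-fixed point of $E'$, Kempf's optimal cocharacters for \eqref{unst} form a principal homogeneous space under a unipotent group \cite{Ke}. The finite group $I$ acts on it, so it fixes one of them. Thus $(J_0,H_0,f_0)$ is unstable relative to $M_0^1$.
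\end{proof}

\subsection{Counting the double cosets}
By Lemmas \ref{resid}, \ref{dich} and \ref{finite}, every $m_x$ is finite. By Lemmas \ref{resid}, \ref{dich} and \ref{vanish}, $m_x=0$ unless $x$ lies in $\cJ(\cO)A(\K)X(\K_0)$. We claim that the $\F$-points of this set form countably many $A(\F)K$-orbits.

Both $X(\K_0)$ and $\Gamma/\val\F^\times\cong\mathbb Q/\mathbb Z$ are countable. So it suffices to show that $\cJ(\cO)x\cap X(\F)$ is a finite union of $K$-orbits, for $x\in X(\F)$. Reduction maps this set to the Galois-fixed points of $J'/\bar{\cH}$. The $I$-fixed locus of $J'/\bar\cH$ is a finite union of $J_0$-orbits, since each such orbit is open in it. By Lang's theorem its $k$-points form finitely many orbits under $J_0(k)$, and hence under $K$.

Two $\F$-points with the same reduction are conjugate under the kernel of reduction over a finite Galois extension. For almost all $i$ the resulting cocycle takes values in a pro-$p$ group, while the Galois group has order prime to $p$. So the cocycle is trivial and the points are $K$-conjugate. This proves the claim.

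The double cosets with $m_x\ne0$ form an ultraproduct of sets. It is countable, and therefore finite. So the right side of \eqref{mackey} is finite. This contradiction proves Theorem~\ref{main}.\qed

\section{Proofs of Theorems~\ref{weil} and \ref{sph}}

\begin{lem}\label{converse}
Suppose that a datum over a number field $F_0$ violates {\rm(FOC)}. There is a finite extension $F_1$ of $F_0$ with the following property. For every non-archimedean local field $F\supset F_1$ and every Weil representation $\omega$, the space $\Hom_{\tilde H(F)}(\pi\otimes\omega,\chi)$ is infinite-dimensional for some irreducible $\pi$ and some $\chi$ belonging to $f$.
\end{lem}

\begin{proof}
As in \S4.1 we may assume that $X$ is quasi-affine and $f=d\tilde f$. By Lemma~\ref{geom} there is a smooth irreducible $Q$-stable set $\Sigma$ of relevant points with a nonconstant invariant function $u$. By relevance, the stabilizers in $Q$ act trivially on the fibres over $\Sigma$ of the $\Ga$-torsor $\tilde J/\ker\tilde f\to X$. After shrinking $\Sigma$, the torsor therefore has a $Q$-equivariant section $s$.

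Embed $X$ equivariantly in a vector space. The top forms on $\Sigma$ obtained by restricting polynomial forms make up a rational $Q$-module, which contains an eigenvector $\vartheta$. Choose $F_1$ so that $G$ splits, these objects are defined, and $\Sigma(F_1)\ne\emptyset$.

The measure $|\vartheta|$ is locally finite on $X(F)$. As $\Phi$ ranges over bounded measurable functions, the integrals
$$\phi\longmapsto\int_{\Sigma(F)}\phi(s(x))\,\Phi(u(x))\,|\vartheta|$$
form an infinite-dimensional space of $Q(F)$-eigenfunctionals on the compactly supported sections of the line bundle given by $(\psi\circ\tilde f)^{-1}$. Enlarging $F_1$, we may assume that $\Sigma$ meets $J(F_1)/H(F_1)$, and then restrict to the open orbit $J(F)/H(F)$.

These functionals are equivalently $\tilde H(F)$-eigenfunctionals, for a character belonging to $f$, on the compact induction of a character of $Q(F)\times F$. That representation is $\omega$ tensored with a principal series of $G(F)$. It has finite length, so one of its constituents has infinite multiplicity.
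\end{proof}

\begin{proof}[Proof of Theorem~\ref{weil}]
Take $H=G$. We have $\Hom_{G(F)}(\omega,\pi)=\Hom_{G(F)}(\pi^\vee\otimes\omega,\mathbb C)$, and characters of $G(F)$ can be absorbed into $\pi$. Now apply Theorem~\ref{main} and Lemma~\ref{converse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sph}]
Consider a sequence of fields with residue characteristics tending to infinity, and let $\F$ be their ultraproduct. A Borel subgroup has finitely many geometric orbits on $X$ \cite{Br,Vi}. So $X(\F)$ is a finite union of orbits $G(\F)/H_j(\F)$ \cite{BS}, and by Lemma~\ref{geom} each $H_j^\circ$ satisfies (FOC), with $V=0$ and $f|_{\fh_j}=0$. The same statements hold over almost all $F_i$, with bounded complexity. Evaluation at a point of each orbit embeds $\Hom_{G(F_i)}(\pi,C^\infty(X(F_i)))$ in $\bigoplus_j\Hom_{H_j^\circ(F_i)}(\pi,\mathbb C)$. By Theorem~\ref{main} the multiplicities cannot tend to infinity along the sequence.
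\end{proof}

\end{document}
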